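\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\S{\mathbb S}
\def\dd{{\rm d}}
\def\zb{\bar z}
\def\pa{\partial}
\def\ka{\kappa}
\def\l{\lambda}
\def\ep{\epsilon}
\def\<{\langle}
\def\>{\rangle}
\def\W{\mathcal W}
\def\cR{\mathcal R}
\def\cF{\mathcal F}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\hY{\widehat Y}
\def\hP{\widehat P}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Global Adjoint Transforms of Willmore Surfaces\\ in the $n$-sphere}
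\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ma introduced the adjoint transform of a Willmore surface in $\S^n$ as a local construction. We show that it exists globally, on the surface itself or on an explicit branched double cover, and that it can be iterated through its own singularities. On a closed surface it changes the Willmore energy by a multiple of $4\pi$. We then attach to every Willmore surface a holomorphic differential of degree at most $n+2$. It vanishes exactly when the surface comes from a twistor curve or, by adjoint transforms, from a Euclidean minimal surface. As applications, the energy of every Willmore 2-sphere in $\S^n$ lies in $4\pi\Z$, as conjectured by Ma, Wang and Wang, and every Willmore torus in $\S^n$ is either of the two kinds above or of finite type.
\end{abstract}

\section{Introduction}

A transform of a class of surfaces becomes a tool for classification once it can be applied to closed surfaces, and applied repeatedly. For Willmore surfaces in $\S^3$ this role is played by Bryant's dual surface \cite{Bryant}. In $\S^4$ it is played by the B\"acklund transforms, which Leschke and Pedit extended across their singularities \cite{LP}. In $\S^n$ a dual surface need not exist \cite{Ejiri}, and Ma \cite{Ma} found the substitute. He proved that near a generic point a Willmore surface $f$ has an \emph{adjoint transform} $\hat f$, that $\hat f$ is Willmore where it is immersed, and that $f$ is adjoint to $\hat f$. He left the singularities aside and named them as the obstacle to a global theory.

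The obstacle is real. For $n\ge5$ the conformal Gauss map of $\hat f$ may fail to be smooth \cite{MWW}, so the method of \cite{LP} does not apply. Ma, Wang and Wang \cite{MWW} got around this for 2-spheres in $\S^5$. Recently Ma, Pedit and Wang \cite{MPW} classified the immersed Willmore 2-spheres in every $\S^n$, using an auxiliary sequence of harmonic maps which stays smooth. Both works are confined to genus zero.

In this paper we prove the global form of Ma's theorem, for every genus and codimension. We single out a class of possibly singular Willmore surfaces, called \emph{tame}, which contains all immersed ones. A tame surface always has a global adjoint transform, unless a certain sextic differential $\Theta$ fails to be a square; in that case it has two on the double cover defined by $\sqrt\Theta$ (Theorem~\ref{thm-existence}). A nonconstant global adjoint transform is tame again, and on a closed surface the energy $\W=\int(1+|\vec H|^2)\,\dd A$ satisfies
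\[
\W(\hat f)\equiv\W(f)\pmod{4\pi}
\]
(Theorem~\ref{thm-duality}). For an immersion the difference is given by the degree of a line bundle.

Since the transform can now be iterated, we may ask where the iteration ends. The answer is governed by a holomorphic differential $q$ of even degree at most $n+2$, which is invariant under adjoint transforms and is Bryant's quartic form when $n=3$. It vanishes if and only if $f$ is of twistor type or arises from a minimal surface in $\R^n$ by at most $(n-3)/2$ adjoint transforms (Theorem~\ref{thm-class}). For closed surfaces this forces $\W(f)\in4\pi\Z$. In genus zero $q$ must vanish. This gives back the classification in \cite{MPW}, now also for tame branched spheres. It also proves the conjecture in \cite[Section~1]{MWW} that Willmore 2-spheres in $\S^n$ have energy in $4\pi\Z$. That was known for $n\le4$ \cite{Bryant,Montiel}, while for general $n$ an observation of Burstall reported in \cite{MWW} gives $2\pi\Z$.

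For a closed immersed surface, $q=0$ also means that the associated family of flat connections has unipotent holonomy. A torus with $q\ne0$ has a spectral curve of finite genus (Theorem~\ref{thm-holonomy}). So the dichotomy proved by Bohle \cite{Bohle} in $\S^4$ holds for Willmore tori in any codimension.

Several of our tools come from elsewhere. The plan of raising the isotropy order by adjoint transforms is Ma's \cite{Ma0,MWW,MPW}. Return maps were introduced by Burstall and Wood \cite{BW}, and their link with the growth of powers of a differential operator is due to Aleman, Pacheco and Wood \cite{APW,PW}. Our saturation of lattices follows G\'erard and Levelt \cite{GL}. Related $\l$-dependent gauges and degree formulas in rank two occur in \cite{BHR,Schulz}. The use of Fredholm families on tori follows Hitchin \cite{Hitchin} and Bohle. What is new is the way poles are excluded: the invariants of all the singular surfaces in a sequence are integral over the ring of analytic functions.

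Section~\ref{sec-surface} recalls the local theory. Section~\ref{sec-global} treats global existence and duality, and Section~\ref{sec-sequence} treats sequences of adjoint transforms. Two analytic lemmas are left to the Appendix.

\section{Willmore surfaces in M\"obius geometry}
\label{sec-surface}

\subsection{Moving frames and adjoint transforms}

We use the notation of \cite{BPP,Ma}. Let $M$ be a connected Riemann surface, $z=x+{\rm i}y$ a local coordinate, $\Delta=4\pa_z\pa_{\zb}$, and $n\ge3$. All bundles are complexified, $\<\,,\>$ is the bilinear extension of the product of $\R^{n+1,1}$, and $\xi^0$ is the time component of a vector $\xi$.

A conformal immersion $f:M\to\S^n$ with metric $e^{2u}|\dd z|^2$ has the canonical lift $Y=e^{-u}(1,f)$. Its mean curvature sphere $V$ has a frame $Y,Y_z,Y_{\zb},N$ whose only nonzero products are $\<Y_z,Y_{\zb}\>=\frac12$ and $\<Y,N\>=-1$. Let $D$ be the connection induced on $V$ and on $V^\bot$. Let $s$ be the Schwarzian and $\ka$ the Hopf differential, and put $\ka_0=\ka$, $\ka_1=D_{\zb}\ka$. For $\psi\in\Gamma(V^\bot)$ we have
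\begin{equation}\label{structure}
\begin{aligned}
Y_{zz}&=-\tfrac s2Y+\ka_0, & N_z&=-2\<\ka,\bar\ka\>Y_z-sY_{\zb}+2\ka_1,\\
Y_{z\zb}&=-\<\ka,\bar\ka\>Y+\tfrac12N,\quad & \psi_z&=D_z\psi+2\<\psi,\ka_1\>Y-2\<\psi,\ka_0\>Y_{\zb},
\end{aligned}
\end{equation}
and the Ricci equation
\begin{equation}\label{ricci}
[D_{\zb},D_z]\psi=2\<\psi,\ka\>\bar\ka-2\<\psi,\bar\ka\>\ka .
\end{equation}
The surface is Willmore if and only if
\begin{equation}\label{willmore}
D_{\zb}\ka_1=-\tfrac{\bar s}2\ka_0,
\end{equation}
and it is then real analytic. By the Gauss equation its energy is
\begin{equation}\label{energy}
\W(f)=\int_M w\,\dd x\,\dd y,\qquad w=(1+|\vec H|^2)e^{2u}=4\<\ka,\bar\ka\>+\Delta\log Y^0 .
\end{equation}
For a closed immersed surface, $\W$ differs from the energy used in \cite{MWW,MPW} by $2\pi\chi(M)\in4\pi\Z$. A constant map has energy zero.

Given a function $\mu$, set
\begin{gather*}
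\hY=\tfrac12|\mu|^2Y+\bar\mu Y_z+\mu Y_{\zb}+N,\qquad P=Y_z+\tfrac\mu2Y,\\
\eta=\ka_1+\tfrac{\bar\mu}2\ka_0,\qquad \rho=\bar\mu_z-2\<\ka,\bar\ka\>,\qquad \hP=\rho P+2\eta .
\end{gather*}
The map $\hat f=[\hY]$ is an \emph{adjoint transform} of the Willmore surface $f$ if
\begin{equation}\label{adjoint}
\mu_z-\tfrac12\mu^2=s,\qquad \<\eta,\eta\>=0 .
\end{equation}
In that case \eqref{structure} becomes
\begin{equation}\label{pair}
\begin{gathered}
Y_z=-\tfrac\mu2Y+P,\qquad \hY_z=\tfrac\mu2\hY+\hP,\qquad P_z=\tfrac\mu2P+\ka,\\
(\bar P)_z=-\tfrac\mu2\bar P+\tfrac12(\rho Y+\hY),\qquad
\psi_z=D_z\psi+2\<\psi,\eta\>Y-2\<\psi,\ka\>\bar P .
\end{gathered}
\end{equation}
Thus $\hat f$ is conformal, and it is constant if and only if $\hP\equiv0$. A constant adjoint transform exists exactly when all mean curvature spheres pass through one point, that is, when $f$ is M\"obius equivalent to a minimal surface in $\R^n$. We then call $f$ \emph{Euclidean minimal}.

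\begin{theorem}[{\cite[Sections 4.2, 4.3]{Ma}}]\label{thm-ma}
Let $f$ be a Willmore immersion.
\begin{enumerate}
\item[(i)] Where $\<\ka,\ka\>\ne0$, a smooth solution $\mu$ of the second equation in \eqref{adjoint} also solves the first.
\item[(ii)] Where an adjoint transform $\hat f$ is immersed, it is Willmore and $f$ is an adjoint transform of $\hat f$. If $\hY/\sigma$ is its canonical lift and a tilde marks the data of the pair $(\hat f,f)$, then $\tilde\mu+\mu=2\sigma_z/\sigma$ and $\tilde\rho=\bar\rho$.
\end{enumerate}
\end{theorem}
Comparing \eqref{pair} for the two pairs, we also get
\begin{equation}\label{tilde}
\tilde P=\hP/\sigma,\qquad \tilde\rho\tilde P+2\tilde\eta=\sigma P .
\end{equation}

\subsection{The associated family}

Let $G$ be a real nondegenerate subbundle of $M\times\C^{n+2}$. Write $\dd=\mathcal D+\cN$, where $\mathcal D$ preserves $G$ and $G^\bot$ and $\cN$ exchanges them, and put
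\[
\dd^\l_G=\mathcal D+\l^{-1}\cN^{1,0}+\l\,\cN^{0,1},\qquad\l\in\C^* .
\]
The \emph{associated family} of a Willmore surface is $\dd^\l=\dd^\l_V$. It is flat because the conformal Gauss map $V$ is harmonic. We denote its components along $\pa_z$ and $\pa_{\zb}$ by $T$ and $\bar T$, so that $[T,\bar T]=0$. The next lemma compares it with the family of the harmonic map $H$ of \cite{Helein,Ma}.

\begin{lemma}\label{lem-gauge}
Let $\hat f$ be adjoint to $f$ and $H=\Span\{Y,\hY\}$. Let $g$ act by $\l$ on $P$, by $\l^{-1}$ on $\bar P$, and trivially on their orthogonal complement. Then $g^{-1}\circ\dd^\l_V\circ g=\dd^\l_H$. Hence the associated families of $f$ and $\hat f$ are gauge equivalent where $\hat f$ is immersed.
\end{lemma}
\begin{proof}
Compute $g^{-1}Tg$ from \eqref{pair}. The factor $\l^{-1}$ appears exactly at the term $P$ of $Y_z$, the term $\hP$ of $\hY_z$, the term $\frac12(\rho Y+\hY)$ of $(\bar P)_z$, and the term $2\<\psi,\eta\>Y$ of $\psi_z$. These are the terms exchanging $H$ and $H^\bot$. For $|\l|=1$ both connections and $g$ are real, so the $(0,1)$ parts agree as well. The pair $(\hat f,f)$ has the same $H$, which gives the last claim.
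\end{proof}

\section{Global adjoint transforms}
\label{sec-global}

\subsection{Motivation and definition}

An adjoint transform can destroy the smoothness of $V$. By Lemma~\ref{lem-gauge}, however, it changes $\dd^\l$ only by a gauge. This suggests admitting those singularities of $\dd^\l$ which a gauge can remove.

Let $\cR_p$ be the ring of germs of complex valued real analytic functions at $p\in M$. It is Noetherian and factorial. Let $\cF_p$ be its field of fractions, and $\cM_p\subset\cF_p$ the field of meromorphic germs. A function, map or subbundle defined on a dense open set is \emph{real-meromorphic} if it is defined over $\cF_p$ near every $p\in M$. Spans are always taken where they have maximal rank. We need two elementary facts.

First, the kernel of $\pa_{\zb}$ in $\cF_p$ is $\cM_p$. To see this, treat $z$ and $\zb$ as independent variables and fix a generic value of $\zb$.

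Second, a nonconstant conformal real-meromorphic map $f:M\to\S^n$ is an analytic immersion on the complement $M^*$ of a discrete set. Indeed, write $f=(A_1,\dots,A_{n+1})/B$ with real germs having no common factor. Since $\sum A_i^2=B^2$, the zeros of $B$ are common zeros, hence isolated. The zero set of $\dd f$ is semianalytic, so it suffices to show that it contains no arc. If it did, we could straighten the arc to $y=0$ and write $f=f(0)+y^kc(x)+O(y^{k+1})$ with $k\ge2$ and $c\not\equiv0$. This contradicts $|f_x|=|f_y|$.

For such a map $e^{2u}$ is real-meromorphic. The vectors $Y,N,\ka_a,\hY,P,\hP$ and their derivatives are real-meromorphic up to the common factor $e^u$, provided $\mu$ is real-meromorphic. So their spans and products are real-meromorphic, and so is $\dd^\l$.

\begin{definition}\label{def-tame}
A \emph{tame Willmore surface} is a nonconstant conformal real-meromorphic map $f:M\to\S^n$ which is Willmore on $M^*$ and has the following property. For each $p\in M$ there is $g\in{\rm GL}_{n+2}(\cF_p[\l,\l^{-1}])$ such that
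\[
g^{-1}Tg=\pa_z+A,\qquad g^{-1}\bar Tg=\pa_{\zb}+B,
\]
where $A$ has entries in $\cR_p[\l,\l^{-1}]$ and $B$ has entries in $\cR_p[\l]$. A \emph{global adjoint transform} of $f$ is a real-meromorphic map $\hat f:M\to\S^n$ adjoint to $f$ on a dense open set. Equivalently, it is given by real-meromorphic solutions $\mu$ of \eqref{adjoint}.
\end{definition}

Every Willmore immersion is tame, with $g=1$. Pulling back by a nonconstant holomorphic map preserves tameness.

\subsection{Existence}

By \eqref{structure}, $E=\Span\{Y,Y_{\zb}\}$ is invariant under $D_{\zb}$, so it is a holomorphic bundle over $M^*$. Its holomorphic sections are
\begin{equation}\label{U}
U=vY_{\zb}-v_{\zb}Y,\qquad\text{where}\quad v_{\zb\zb}+\tfrac{\bar s}2v=0 .
\end{equation}
If we put $\bar\mu=-2v_{\zb}/v$, then $U=v\bar P$ and the equation for $v$ becomes the first equation in \eqref{adjoint}. So its solutions correspond to the $D_{\zb}$-invariant lines $L=\C\bar P\subset E$.

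\begin{lemma}\label{lem-extend}
Let $f$ be tame. Then $E$, and every real-meromorphic $D_{\zb}$-invariant line $L\subset E$, extends to a holomorphic bundle on $M$ whose meromorphic sections are the real-meromorphic solutions of $D_{\zb}U=0$.
\end{lemma}
\begin{proof}
Fix $p$. Solving order by order in $\l$, we find $\Psi\in{\rm GL}_{n+2}(\cR_p[[\l]])$ with $(\pa_{\zb}+B)\Psi=0$. The columns of $g\Psi$, multiplied by a power of $\l$, are $n+2$ independent solutions of $\bar T\xi=0$ in $\cF_p[[\l]]^{n+2}$. Among all such systems choose one whose determinant has least order in $\l$.

Its values at $\l=0$ are killed by $D_{\zb}$. If they were dependent over $\cF_p$, they would be dependent over the field of constants $\cM_p$. We could then replace one column by an $\cM_p$-combination divided by $\l$, and lower the order. So $\cF_p^{n+2}$ has a basis killed by $D_{\zb}$.

In this basis $D_{\zb}=\pa_{\zb}$, and the reduced echelon basis of any invariant subspace is again killed by $D_{\zb}$. This gives real-meromorphic holomorphic frames of $E$ and $L$ on a punctured disc. Their zeros and poles form a discrete semianalytic set, so they do not accumulate at $p$. We use these frames to extend the bundles.
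\end{proof}

The discriminant of the second equation in \eqref{adjoint} is the differential
\[
\Theta=\big(\<\ka_0,\ka_1\>^2-\<\ka_0,\ka_0\>\<\ka_1,\ka_1\>\big)\dd z^6 .
\]
By \eqref{willmore} it is holomorphic on $M^*$, hence meromorphic on $M$. We shall see in Section~\ref{sec-sequence} that it has no poles.

\begin{theorem}\label{thm-existence}
Let $f:M\to\S^n$ be a tame Willmore surface.
\begin{enumerate}
\item[(i)] If $\<\ka,\ka\>\equiv0$, the global adjoint transforms correspond to the holomorphic line subbundles of $E$. There are infinitely many.
\item[(ii)] If $\<\ka,\ka\>\not\equiv0$ and $\Theta\equiv0$, there is exactly one.
\item[(iii)] If $\Theta\not\equiv0$, there are exactly two when $\Theta$ is the square of a cubic differential on $M$, and none otherwise. In the latter case there are two on the branched double cover defined by $\sqrt\Theta$.
\end{enumerate}
\end{theorem}
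\begin{proof}
In case (i), differentiating twice and using \eqref{willmore} gives $\<\ka_a,\ka_b\>=0$ for all $a,b$. So $\<\eta,\eta\>=0$ for every $\mu$. Now apply Lemma~\ref{lem-extend}, and recall that a holomorphic bundle on a Riemann surface has a meromorphic frame.

In the other cases $\<\ka,\ka\>\not\equiv0$, and $\<\eta,\eta\>=0$ is equivalent to $\<\ka,\eta\>^2\dd z^6=\Theta$. Here $\<\ka,\eta\>=\<\ka_0,\ka_1\>+\frac{\bar\mu}2\<\ka,\ka\>$ is the coefficient of a cubic differential. So real-meromorphic solutions $\mu$ correspond to meromorphic square roots of $\Theta$. They define adjoint transforms by Theorem~\ref{thm-ma}(i).
\end{proof}

No cover is needed if $M$ is closed of genus at most one, since $\Theta$ is then zero or a constant multiple of $\dd z^6$. None is needed for $n=3$, where $\Theta=0$, or for $n=4$, where $\Theta=-\det(\ka_0,\ka_1)^2\dd z^6$. For $n\ge5$ it cannot be avoided.

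\begin{example}
Consider a graph $(\zeta,\phi(\zeta))$ in $\C\times\R^3$ with 4-jet
\[
\phi=2\,{\rm Re}\,(a\zeta^2+b\zeta^2\bar\zeta+c\,\zeta^3\bar\zeta)+e|\zeta|^4,\qquad a=(1,0,0),\quad b=(0,1,{\rm i}).
\]
At the origin the Willmore equation expresses $\Delta^2\phi$ through derivatives of order at most three. So it fixes $e$ and leaves $c$ free. By the Cauchy--Kovalevskaya theorem the jet belongs to a Willmore graph. In a conformal coordinate $z=\zeta+O(|\zeta|^3)$ we have $\ka_0=2a$ and $\ka_1=2b$ at the origin, while $D_z\ka_1-6c$ is independent of $c$ there. Hence $\Theta(0)=0$, and $\Theta_z(0)+96\<b,c\>$ is independent of $c$. For generic $c$ the zero is simple, and no neighbourhood of the origin carries a global adjoint transform. We do not know a \emph{closed} surface on which $\Theta$ is not a square.
\end{example}

\subsection{Duality theorem}

We first compare the energy densities $w$ and $\hat w$ of $f$ and $\hat f$. Let $U=v\bar P$ be a local holomorphic section of $L$. Then
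\begin{equation}\label{logv}
\Delta\log|v|^2=-2(\mu_{\zb}+\bar\mu_z).
\end{equation}
Where $\hat f$ is immersed, Theorem~\ref{thm-ma}(ii) gives
\[
4\<\tilde\ka,\bar{\tilde\ka}\>=2\tilde\mu_{\zb}-2\rho=\Delta\log\sigma+\Delta\log|v|^2+4\<\ka,\bar\ka\>.
\]
We insert this in \eqref{energy} for the lift $\hY/\sigma$. The terms with $\sigma$ cancel, and
\begin{equation}\label{density}
\hat w-w=\Delta\log\big(|v|^2\,\hY^0/Y^0\big).
\end{equation}
This also holds, with $\hat w=0$, when $\hat f$ is constant. For then $(\log\hY^0)_z=\mu/2$ and $\rho=0$, so \eqref{logv} gives $\Delta\log(|v|^2\hY^0)=-4\<\ka,\bar\ka\>$.

\begin{theorem}\label{thm-duality}
Let $\hat f$ be a global adjoint transform of a tame Willmore surface $f:M\to\S^n$.
\begin{enumerate}
\item[(i)] Either $\hat f$ is constant, or it is a tame Willmore surface and $f$ is a global adjoint transform of $\hat f$.
\item[(ii)] If $M$ is closed and $\W(f)<\infty$, then $\W(\hat f)<\infty$ and $\W(\hat f)-\W(f)\in4\pi\Z$.
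\item[(iii)] If $f$ is an immersion, then $\hat f$ is real analytic on all of $M$. If moreover $M$ is closed, then
\[
\W(\hat f)=\W(f)-4\pi\big(\deg L+\chi(M)\big).
\]
\end{enumerate}
\end{theorem}
\begin{proof}
The gauges in Lemma~\ref{lem-gauge} lie in ${\rm GL}_{n+2}(\cF_p[\l,\l^{-1}])$ for every $p$. So (i) follows from that lemma and Theorem~\ref{thm-ma}(ii).

For the rest, observe that
\begin{equation}\label{lift}
|v|^2\hY=2|v_{\zb}|^2Y-2\bar v\,v_{\zb}Y_z-2v\,\overline{v_{\zb}}\,Y_{\zb}+|v|^2N .
\end{equation}
On $M^*$ this is an analytic future pointing null vector wherever $U$ is holomorphic and nonzero, even at zeros of $v$. This proves the first claim of (iii).

Let $M$ be closed. Choose a nonzero meromorphic section $U$ of $L$ (Lemma~\ref{lem-extend}) and a nonzero meromorphic vector field $\phi\,\pa_z$. Put
\[
h=|\phi|^2|v|^2\,\hY^0/Y^0 .
\]
Here $|v|^2=2\<U,\bar U\>$. A change of coordinate $z\mapsto z'$ multiplies $Y$ and $|\phi|$ by $|\dd z'/\dd z|$, and divides $\hY$ by the same factor. So $h$ is a real-meromorphic function on $M$. By \eqref{lift} it is smooth and positive off a finite set, and there $\Delta\log h=\hat w-w\ge-w$. Lemma~\ref{lem-flux} and the divergence theorem show that $\hat w$ is integrable and that
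\[
\W(\hat f)-\W(f)=-2\pi\sum_{p\in M}\ord_ph,
\]
where every $\ord_ph$ is even. This proves (ii). For an immersion, \eqref{lift} gives $\ord_ph=2\ord_pU+2\ord_p\phi$, which completes (iii).
\end{proof}

\begin{remark}
The singular points of a tame surface of finite energy are branch points in the usual sense. Since $\Delta\log e^{2u}=-2Ke^{2u}\ge-2w$, Lemma~\ref{lem-flux} shows that the curvature $K$ is integrable. So the area and the $L^2$ norm of the second fundamental form are finite. By \cite[Theorem~3.1]{KL}, such a conformal immersion of a punctured disc extends as a $W^{2,2}$ map, with $u-k\log|z|$ continuous for some integer $k\ge0$.
\end{remark}

\section{Sequences of adjoint transforms}
\label{sec-sequence}

\subsection{Return maps}

Let $f$ be tame, fix $p\in M$, and write $F=\cF_p$. Gauges will be taken in ${\rm GL}_{n+2}(F[\l,\l^{-1}])$. Let $\nu(k)$ be the largest pole order at $\l=0$ of $T^i\xi$, for $i\le k$ and $\xi\in F^{n+2}$. This is the largest pole order of the coefficients of the operators $T^i$, so by analyticity it does not depend on $p$. A gauge changes $\nu$ by a bounded amount. We call $f$ \emph{bounded} if $\nu$ is bounded.

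Suppose that in some gauge
\begin{equation}\label{normal}
T=\delta+\l^{-2}\iota\tau,\qquad \tau\delta^i\iota=0\quad(0\le i\le d-2).
\end{equation}
Here $\delta$ is $\pa_z$ plus a matrix over $F$, and $\tau:F^{n+2}\to X$, $\iota:X\to F^{n+2}$ are linear, with $\dim_FX=2$. Then $R=\tau\delta^{d-1}\iota$ is an $F$-linear endomorphism of $X$. We call it a \emph{return map of order $d$}.

\begin{lemma}\label{lem-return}
The germs $\tr R$ and $\det R$ are holomorphic at $p$. If $R$ is not nilpotent, then $\nu(k)=2k/d+O(1)$. In that case $d$ and the polynomial $\det(1-t^dR)$ depend only on the gauge class of $T$, and this polynomial has degree at most $n+2$ in $t$.
\end{lemma}
\begin{proof}
Put $\l=\ep^d$ and $S=\ep^2T$. A \emph{lattice} is the $F[[\ep]]$-span of a basis of $F((\ep))^{n+2}$. If $S$ preserves a lattice $\Lambda$, it induces an $F$-linear map $S_0$ on $\Lambda/\ep\Lambda$. The polynomial $\det(1-tS_0)$ is the same for all invariant lattices. Indeed, any two are joined by a chain of invariant lattices in which neighbours satisfy $\ep\Lambda\subset\Lambda'\subset\Lambda$. Then $\Lambda/\ep\Lambda$ and $\Lambda'/\ep\Lambda'$ are both extensions built from $\Lambda/\Lambda'$ and $\Lambda'/\ep\Lambda$.

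We compute this polynomial with two lattices. For $i\le d-2$ let $X_i$ be the span of $\iota X,\dots,\delta^i\iota X$, so that $X_i\subset\ker\tau$. Let $X_{d-1}=F^{n+2}$. The operator $S=\ep^2\delta+\ep^{2-2d}\iota\tau$ preserves
\[
\Lambda=\sum_{i=0}^{d-1}\ep^{2i}X_i[[\ep]].
\]
On $\Lambda/\ep\Lambda=\bigoplus X_i/X_{i-1}$ the map $S_0$ permutes the summands cyclically, and $S_0^d=\iota\tau\delta^{d-1}$ on $X_0$. Therefore
\begin{equation}\label{charpoly}
\det(1-tS_0)=\det(1-t^dR).
\end{equation}
If $R$ is not nilpotent, then $S^k\Lambda$ lies in $\Lambda$ but not in $\ep\Lambda$, for all $k$. This gives $\nu(k)=2k/d+O(1)$, and the remaining claims about this case follow.

Now pass to the gauge of Definition~\ref{def-tame}. Put
\[
\Gamma_0=\cR_p[[\ep]]^{n+2},\qquad\Gamma=\sum_{k\ge0}S^k\Gamma_0 .
\]
By the Leibniz rule $\Gamma$ is an $\cR_p[[\ep]]$-module. Its elements have coefficients in $\cR_p$, because $A$ does. Their pole orders in $\ep$ are bounded, because $S$ preserves a lattice. Hence $\Gamma_0\subset\Gamma\subset\ep^{-c}\Gamma_0$ for some $c$. So $\Gamma$ spans an invariant lattice $\Lambda'$, and $\Gamma/\ep\Gamma_0$ is finitely generated over the Noetherian ring $\cR_p$.

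The image of $\Gamma$ in $\Lambda'/\ep\Lambda'$ is thus a finitely generated $\cR_p$-module which spans and is stable under $S_0$. It follows that the eigenvalues of $S_0$ are integral over $\cR_p$. As $\cR_p$ is integrally closed, the coefficients of \eqref{charpoly} lie in $\cR_p$.

Finally, $\bar T$ preserves $\Gamma_0$ and commutes with $S$, so it preserves $\Lambda'$. On $\Lambda'/\ep\Lambda'$ it induces an operator $\pa_{\zb}+B'$ commuting with $S_0$. Thus $\pa_{\zb}S_0=[S_0,B']$, and the coefficients of \eqref{charpoly} are killed by $\pa_{\zb}$.
\end{proof}

A change of coordinate multiplies $T$, and hence $S_0$, by $\dd z/\dd z'$. So if return maps of order $d$ exist at every point, then $\tr R\,\dd z^d$ and $\det R\,\dd z^{2d}$ are holomorphic differentials on $M$.

We shall reach the form \eqref{normal} as follows. For any of the families $\dd^\l_G$, the gauge which is $1$ on $G$ and $\l$ on $G^\bot$ turns the $z$-component into
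\begin{equation}\label{beta}
\delta+\l^{-2}\beta,\qquad\delta=\pa_z-\beta,
\end{equation}
where $\beta$ equals $\cN(\pa_z)$ on $G$ and zero on $G^\bot$.

\subsection{The canonical sequence}

Let $I_i=\Span\{D_z^l\ka_a: l\le i,\ a=0,1\}$, with $I_{-1}=0$. These bundles do not depend on the coordinate, since $I_0=\cN^{1,0}V$. Let $j=j(f)$ be the least $i$ with $\<I_i,I_0\>\not\equiv0$. If there is none, we put $j=\infty$ and say that $f$ is of \emph{twistor type}; the name is explained in Subsection~\ref{subsec-class}. Induction with \eqref{ricci} gives
\begin{equation}\label{commute}
D_{\zb}D_z^i\ka_a\equiv D_z^iD_{\zb}\ka_a\pmod{I_{i-1}}\qquad(i\le j).
\end{equation}

We often use the following consequence of the product rule, valid for any metric connection. If $\<D_z^i\xi,\xi'\>=0$ for all $i<l$, then $\<D_z^r\xi,D_z^{r'}\xi'\>$ vanishes for $r+r'<l$, and equals $(-1)^{r'}\<D_z^l\xi,\xi'\>$ for $r+r'=l$. In particular $\<D_z^l\xi,\xi\>=0$ if $\xi'=\xi$ and $l$ is odd.

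\begin{proposition}\label{prop-step}
Let $f$ be tame with $j<\infty$. Then $j\le n-3$, and one of the following holds.
\begin{enumerate}
\item[(a)] $f$ has a return map which is not nilpotent.
\item[(b)] $f$ is Euclidean minimal.
\item[(c)] $f$ has a distinguished nonconstant global adjoint transform $\hat f$, and $j(\hat f)=j+2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $m_{ab}=\<D_z^j\ka_a,\ka_b\>$. The matrix $m$ is nonzero, symmetric for even $j$ and skew for odd $j$. If $m_{ab}\ne0$, then the matrix $\<D_z^r\ka_a,D_z^{r'}\ka_b\>$, $0\le r,r'\le j$, is anti-triangular and invertible. Hence $j+1\le{\rm rank}\,V^\bot=n-2$.

\emph{Step 1: the return map of $V$.} Apply \eqref{beta} with $G=V$. Then $\beta=\iota\tau$, where $\tau$ is the projection onto $X=V/E$ with kernel $E\oplus V^\bot$, and $\iota Y_z=\ka_0$, $\iota(N/2)=\ka_1$. By \eqref{structure}, $\delta^i\ka_a=D_z^i\ka_a$ for $i\le j$, and
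\begin{gather*}
\delta^{j+1}\ka_a=D_z^{j+1}\ka_a+2m_{a1}Y-2m_{a0}Y_{\zb},\\
\tau\delta^{j+2}\ka_a=2m_{a1}Y_z-2m_{a0}\,(N/2).
\end{gather*}
So we have a return map of order $j+3$ with determinant $4\det m$. If $\det m\not\equiv0$, we are in case (a).

\emph{Step 2: the distinguished transform.} Let $\det m\equiv0$. A nonzero skew $2\times2$ matrix is invertible, so $j$ is even and $m$ is symmetric of rank one. By \eqref{commute} and \eqref{willmore},
\[
(m_{00})_{\zb}=2m_{01},\qquad(m_{01})_{\zb}=m_{11}-\tfrac{\bar s}2m_{00}.
\]
Hence $m_{00}\not\equiv0$. Put $\bar\mu=-2m_{01}/m_{00}$. Since $m_{00}m_{11}=m_{01}^2$, these equations give $\bar\mu_{\zb}=\frac12\bar\mu^2+\bar s$. Moreover,
\begin{equation}\label{etaperp}
\<I_j,\eta\>=0,
\end{equation}
and in particular $\<\eta,\eta\>=0$. So $\mu$ solves \eqref{adjoint}. The class of $\hY$ spans the kernel of the form $\<D_z^j\iota\,\cdot\,,\iota\,\cdot\,\>$ on $V/E$, so $\hat f=[\hY]$ does not depend on the coordinate. It is a global adjoint transform.

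\emph{Step 3: the return map of $H$.} Let $\nabla$ be the projection of $\pa_z$ to $H^\bot$. By \eqref{pair},
\begin{equation}\label{nabla}
\nabla P=\tfrac\mu2P+\ka,\qquad\nabla\psi=D_z\psi-2\<\psi,\ka\>\bar P\quad(\psi\in\Gamma(V^\bot)).
\end{equation}
Put $k=j+2$. For $i<k$ we get $\nabla^iP\in\C P+I_j$ and, by \eqref{etaperp}, $\nabla^i\eta=D_z^i\eta$. All these vectors are orthogonal to $P$ and to $\eta$. For $\<D_z^{j+1}\eta,\eta\>$ this holds because $j+1$ is odd, and for the others by \eqref{etaperp}. Therefore
\[
\<\nabla^i\xi,\xi'\>=0\qquad\text{for }i<k\text{ and }\xi,\xi'\in\Span\{P,\hP\}.
\]
As $k$ is even, the products of order $k$ are symmetric. Denote them by
\[
a=\<\nabla^kP,P\>,\qquad b=\<\nabla^kP,\hP\>,\qquad c=\<\nabla^k\hP,\hP\>.
\]
By \eqref{nabla}, $a=-m_{00}\not\equiv0$.

By Lemma~\ref{lem-gauge} we may apply \eqref{beta} with $G=H$. Now $X=H$, $\tau$ is the orthogonal projection, $\iota Y=P$ and $\iota\hY=\hP$. For $\xi\in\Gamma(H^\bot)$,
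\[
\delta\xi=\nabla\xi+\<\xi,\hP\>Y+\<\xi,P\>\hY .
\]
This gives a return map of order $k+2=j+4$, namely
\[
RY=bY+a\hY,\qquad R\hY=cY+b\hY .
\]
It has trace $2b$ and determinant $b^2-ac$. So either we are in case (a), or $b=c=0$. If $\hP\equiv0$, we are in case (b).

\emph{Step 4: the value of $j(\hat f)$.} Suppose that $b=c=0$ and $\hP\not\equiv0$. Since $k+1$ is odd, also $\<\nabla^{k+1}\hP,\hP\>=0$. Hence $Q=\Span\{P,\hP,\nabla\hP\}$ satisfies $\<\nabla^iQ,Q\>=0$ for $i<k$. By \eqref{tilde}, and by \eqref{nabla} for the pair $(\hat f,f)$, both $\tilde\ka$ and $\tilde\eta$ lie in $Q$. They span the bundle $I_0$ of $\hat f$. The second equation in \eqref{nabla} then shows by induction that $\tilde D_z^i=\nabla^i$ on this bundle for $i\le k$. So $j(\hat f)\ge k$. Finally \eqref{tilde} gives
\[
\<\tilde D_z^k\tilde\eta,\tilde\eta\>=\tfrac14\sigma^2a\not\equiv0,
\]
so $j(\hat f)=k$.
\end{proof}

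By Theorem~\ref{thm-duality} the new surface $\hat f$ is tame, so we may repeat the construction. We obtain the \emph{canonical sequence} $f=f_0,f_1,\dots,f_r$ with $j(f_i)=j+2i\le n-3$. It ends with case (a) or (b), and $r\le(n-3)/2$.

\begin{definition}
If $f$ is of twistor type, or if its canonical sequence ends with case (b), put $q=0$. Otherwise let $R$ be the non-nilpotent return map of $f_r$, of order $d$. Put $q=\det R\,\dd z^{2d}$ if $\det R\not\equiv0$, and $q=\tr R\,\dd z^d$ if $\det R\equiv0$.
\end{definition}

By Lemma~\ref{lem-return}, $q$ is holomorphic on all of $M$ and has degree at most $n+2$. The degree is even, since the trace is used only in Step~3, where $d=j+4$ is even. If $\Theta\not\equiv0$, Step~1 gives $q=-4\Theta$, so $\Theta$ has no poles. For $n=3$, Step~3 gives $q=-2\rho\<\ka,\ka\>\dd z^4$, a constant multiple of Bryant's quartic form.

\subsection{Classification and quantization}
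\label{subsec-class}

Let $f$ be of twistor type. Then $I=\bigcup_iI_i$ is isotropic, and it is $D$-parallel by \eqref{commute}. The real bundle $C=(V\oplus I\oplus\bar I)^\bot$ is $D$-parallel and orthogonal to $\ka_a$ and $\bar\ka_a$, so it is constant by \eqref{structure}. The bundle
\[
Z=\Span\{Y,Y_z\}\oplus I
\]
is invariant under $\pa_z$ and maximal isotropic in the even dimensional space $C^\bot$. Being real-meromorphic, it extends to an antiholomorphic curve on all of $M$. This is a twistor curve, and $f$ is its projection $Z\cap\bar Z$; compare \cite{MPW}.

\begin{theorem}\label{thm-class}
For a tame Willmore surface $f:M\to\S^n$ the following are equivalent.
\begin{enumerate}
\item[(i)] $q\equiv0$.
\item[(ii)] $f$ is of twistor type, or it arises from a Euclidean minimal surface by at most $(n-3)/2$ global adjoint transforms.
\item[(iii)] $f$ is bounded.
\end{enumerate}
If these hold, $M$ is closed and $\W(f)<\infty$, then $\W(f)\in4\pi\Z$. In all cases $q$ is unchanged by nonconstant global adjoint transforms.
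\end{theorem}
\begin{proof}
The implication (i)$\Rightarrow$(ii) follows from the canonical sequence, read backwards with Theorem~\ref{thm-duality}(i). The implication (iii)$\Rightarrow$(i) follows from Lemmas~\ref{lem-gauge} and~\ref{lem-return}.

Assume (ii). In the twistor case let $g$ be $\l^{-1}$ on $I$, $\l$ on $\bar I$, and $1$ on $V\oplus C$. Since $\cN^{1,0}V\subset I$ and $\cN^{1,0}(I\oplus C)=0$, we have $g^{-1}Tg=\pa_z$. By reality,
\begin{equation}\label{trivial}
g^{-1}\circ\dd^\l\circ g=\dd .
\end{equation}
In the other case Lemma~\ref{lem-gauge} gauges $\dd^\l$ to a family $\dd^\l_H$ with $\hP=0$. The further gauge $Y\mapsto\l Y$, $\hY\mapsto\l^{-1}\hY$, trivial on $H^\bot$, turns its $z$-component into $\pa_z$. So (iii) holds in both cases. The invariance of $q$ now follows from (iii) if $q\equiv0$, and from Lemma~\ref{lem-return} otherwise.

It remains to find the energy. If the canonical sequence ends with a Euclidean minimal surface, one more adjoint transform gives a constant map. Then $\W(f)\in4\pi\Z$ by Theorem~\ref{thm-duality}(ii).

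In the twistor case take a local frame $\psi_1,\dots,\psi_l$ of $I$ with $D_z\psi_i=0$, and let $\gamma=\det\<\psi_i,\bar\psi_{i'}\>$. The trace of $[D_{\zb},D_z]$ on $I$ is $-(\log\gamma)_{z\zb}$. By \eqref{ricci} it also equals $-2\<\ka,\bar\ka\>$, so $\Delta\log\gamma=8\<\ka,\bar\ka\>$. The multivector
\[
\zeta=Y\wedge Y_z\wedge\psi_1\wedge\dots\wedge\psi_l
\]
represents $Z$ and satisfies $\zeta_z=0$. Measure it with the positive Hermitian form $\<\xi,\bar\xi\>+2|\xi^0|^2$. Its Gram matrix is a rank one perturbation of a block diagonal matrix whose first row is zero, and we find $|\zeta|^2=(Y^0)^2\gamma$. By \eqref{energy}, $\Delta\log|\zeta|^2=2w$. Therefore $\W(f)$ is $2\pi$ times the Pl\"ucker degree of $Z$. On the variety of maximal isotropic subspaces of an even dimensional quadratic space, the Pl\"ucker line bundle is the square of the pure spinor bundle. So this degree is even.
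\end{proof}

A 2-sphere carries no nonzero holomorphic differential of positive degree. Hence we obtain:

\begin{corollary}
Every tame Willmore 2-sphere in $\S^n$ satisfies (ii) of Theorem~\ref{thm-class}. If its energy is finite, in particular if it is immersed, then its energy is an integer multiple of $4\pi$.
\end{corollary}

\begin{remark}
Every positive multiple of $4\pi$ is attained by an immersed Willmore sphere in $\S^4$ \cite{Montiel}. So the set of energies is now known exactly for all $n\ge4$. Some hypothesis on singular points is necessary, since Chen and Li \cite{CL} construct non-round Willmore spheres with singular points and energy arbitrarily close to $4\pi$.
\end{remark}

\subsection{Characterization by holonomy}

On a torus the holonomy of $\dd^\l$ is abelian. The joint eigenvalues of two generators form an analytic curve over $\C^*$, and its normalization is the \emph{spectral curve}. Following \cite{Hitchin,Bohle}, we say that $f$ is of \emph{finite type} if these eigenvalues are not all constant and the spectral curve, possibly disconnected, can be compactified by finitely many points.

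\begin{theorem}\label{thm-holonomy}
Let $f:M\to\S^n$ be a Willmore immersion of a closed Riemann surface. Then $q\equiv0$ if and only if $\dd^\l$ has unipotent holonomy for every $\l\in\C^*$. If $M$ is a torus and $q\not\equiv0$, then $f$ is of finite type.
\end{theorem}
\begin{proof}
Let $q\equiv0$ and fix $\l$. A real-meromorphic parallel section of an analytic flat bundle has constant coefficients in any local parallel frame, so it is analytic everywhere. In the twistor case \eqref{trivial} therefore shows that the holonomy is trivial.

In the other case there is an orthogonal real-meromorphic gauge $g$ with $g^{-1}\circ\dd^\l\circ g=\dd^\l_H$, where $H$ contains a constant null vector $e$. Since $\hP=0$, we have $\dd^\l_He=0$, and $\dd^\l_H-\dd$ maps $e^\bot$ into $\C e$. So $ge$ is a global parallel section, and $g$ provides a parallel frame of $(ge)^\bot/\C ge$. The holonomy is orthogonal, so it is unipotent.

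Conversely, suppose the holonomy is always unipotent. Let $J$ be the augmentation ideal of $\C[\pi_1M]$. By Kolchin's theorem $J^{n+2}$ acts as zero for every $\l$. Let $\mathcal U$ be the flat bundle with the finite dimensional fibre $\C[\pi_1M]/J^{n+2}$. Evaluation at $1$ identifies the parallel homomorphisms from $\mathcal U$ to $(M\times\C^{n+2},\dd^\l)$ with the fibre $\C^{n+2}$ at the base point.

By Lemma~\ref{lem-kernel} these homomorphisms have a basis holomorphic at $\l=0$. Apply it to the local parallel section of $\mathcal U$ through $1$. We get a $\dd^\l$-parallel frame $\Psi(z,\l)$ on a disc, holomorphic at $\l=0$ and invertible for small $\l\ne0$. Its determinant does not depend on $z$, so $\Psi^{-1}$ has a pole of finite order at $\l=0$. Since $T^k\xi=\Psi\,\pa_z^k(\Psi^{-1}\xi)$, the surface is bounded, and $q\equiv0$ by Theorem~\ref{thm-class}.

Now let $M$ be a torus and $q\not\equiv0$. The holonomy is trivial at $\l=1$ and is not always unipotent, so its eigenvalues are not all constant. Let $\mathcal A_\l$ be the algebra of matrices commuting with the holonomy at the base point. It consists of the values of the parallel endomorphisms. By Lemma~\ref{lem-kernel}, off a discrete set $\l\mapsto\mathcal A_\l$ agrees with a holomorphic map from $\C$ to a Grassmannian. Since $\mathcal A_{1/\bar\l}=\overline{\mathcal A_\l}$, the same holds at infinity. So $\mathcal A_\l$, and hence its centre $\mathcal Z_\l$, depends rationally on $\l$.

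The projections onto the joint generalized eigenspaces of the holonomy lie in $\mathcal Z_\l$. Each element of $\mathcal Z_\l$ has a single eigenvalue on each of these spaces. Otherwise it would split one of them into two nonzero invariant summands with the same composition factors. A nonzero equivariant map between the summands would then be an element of $\mathcal A_\l$ not commuting with it.

Choose a matrix polynomial $\Xi(\l)$, lying in $\mathcal Z_\l$ for generic $\l$, which separates these eigenspaces at one generic value of $\l$. Off a discrete set, the eigenvalues of $\Xi(\l)$ then correspond bijectively to the joint eigenvalues of the holonomy. So the spectral curve is the normalization of the reduced algebraic curve $\det(t-\Xi(\l))=0$ over $\C^*$.
\end{proof}

\begin{corollary}
A Willmore torus immersed in $\S^n$ is of twistor type, or arises from a Euclidean minimal surface by at most $(n-3)/2$ global adjoint transforms, or is of finite type. If its energy is not a multiple of $4\pi$, it is of finite type.
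\end{corollary}

\renewcommand{\thetheorem}{A-\arabic{theorem}}
\setcounter{theorem}{0}
\section*{Appendix}

Here we prove the two analytic lemmas used above. For real analytic germs $A,B$ at $0$, let $\ord A$ be the lowest degree in the Taylor series of $A$, and let $\ord(A/B)=\ord A-\ord B$.

\begin{lemma}\label{lem-flux}
Let $h$ be real-meromorphic near $0$, and smooth and positive on a punctured disc. Suppose $\Delta\log h\ge-w$ with $w$ integrable. Then $\ord h$ is even, $\Delta\log h$ is integrable near $0$, and
\[
\lim_{r\to0}\int_{|z|=r}\pa_r\log h\;|\dd z|=2\pi\ord h .
\]
\end{lemma}
\begin{proof}
Write $h=A/B$ with $A,B$ real. The lowest homogeneous part of $AB\ge0$ is nonnegative, so it has even degree. Thus $\ord h$ is even.

Regard $A$ as a power series in $z$ and $\zb$. As $r\to0$, the holomorphic functions $r^{-\ord A}A(r\zeta,r/\zeta)$ converge uniformly on $\frac12\le|\zeta|\le2$ to a nonzero Laurent polynomial. Factoring out their zeros near $|\zeta|=1$ by Hurwitz's theorem, we see that the means of their log-moduli over this circle stay bounded. The same holds for $B$. So the mean of $\log h$ over $|z|=r$ is $\ell(r)=\ord h\cdot\log r+O(1)$.

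The integral in the statement is $2\pi r\ell'(r)$. By the divergence theorem and the hypothesis, it has a limit in $[-\infty,\infty)$. The estimate for $\ell$ forces this limit to be $2\pi\ord h$. Since it is finite, $\Delta\log h$ is integrable.
\end{proof}

\begin{lemma}\label{lem-kernel}
Let $\nabla+\l^{-1}\Phi'+\l\Phi''$ be a family of connections on a vector bundle over a closed Riemann surface, with $\Phi'$ of type $(1,0)$ and $\Phi''$ of type $(0,1)$. Let $\l_0\in\C$. Then there are smooth sections, holomorphic in $\l$ near $\l_0$, which form a basis of the parallel sections for all $\l\ne\l_0$ near $\l_0$.
\end{lemma}
\begin{proof}
The operators $\bar\pa_\l=\nabla^{0,1}+\l\Phi''$ form a holomorphic family of Fredholm operators $W^{1,2}\to L^2$. Let $\Pi$ be the orthogonal projection onto the range of $\bar\pa_{\l_0}$. Its kernel is finite dimensional and consists of smooth forms. Near $\l_0$ the operator $\Pi\bar\pa_\l$ maps onto that range, so its kernels form a holomorphic bundle of finite rank. By elliptic regularity a holomorphic frame of this bundle is holomorphic with values in $C^\infty$.

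The parallel sections are the elements of this bundle with $\bar\pa_\l\xi=0$ and $(\l\nabla^{1,0}+\Phi')\xi=0$. Evaluated at the points of the surface, these are linear equations with coefficients holomorphic in $\l$. Finitely many of them attain the maximal rank on a punctured neighbourhood of $\l_0$. Cramer's rule gives the basis.
\end{proof}

\end{document}
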